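\documentclass[12pt,a4paper]{amsart}
\usepackage{amsmath,amssymb,amsthm,enumerate,hyperref}

\newtheorem{lem}{Lemma}[section]
\newtheorem{thm}[lem]{Theorem}
\newtheorem{prop}[lem]{Proposition}
\newtheorem{cor}[lem]{Corollary}
\newtheorem{defn}[lem]{Definition}
\newtheorem{introthm}{Theorem}
\renewcommand{\theintrothm}{\Alph{introthm}}
\newtheorem{introcor}[introthm]{Corollary}

\DeclareMathOperator{\GL}{GL}\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\Sp}{Sp}\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Ind}{Ind}\DeclareMathOperator{\Res}{Res}
\DeclareMathOperator{\Ann}{Ann}\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\tr}{tr}\DeclareMathOperator{\Irr}{Irr}
\newcommand{\C}{\mathbb C}\newcommand{\R}{\mathbb R}
\newcommand{\fa}{\mathfrak a}\newcommand{\fb}{\mathfrak b}
\newcommand{\fg}{\mathfrak g}\newcommand{\fh}{\mathfrak h}
\newcommand{\fj}{\mathfrak j}\newcommand{\fk}{\mathfrak k}
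\newcommand{\fl}{\mathfrak l}\newcommand{\fm}{\mathfrak m}
\newcommand{\fp}{\mathfrak p}\newcommand{\fq}{\mathfrak q}
\newcommand{\fr}{\mathfrak r}\newcommand{\fs}{\mathfrak s}
\newcommand{\fu}{\mathfrak u}
\newcommand{\gl}{\mathfrak{gl}}\newcommand{\fsl}{\mathfrak{sl}}
\newcommand{\fso}{\mathfrak{so}}\newcommand{\fsp}{\mathfrak{sp}}
\newcommand{\bA}{\mathbf A}\newcommand{\bG}{\mathbf G}
\newcommand{\bH}{\mathbf H}\newcommand{\bL}{\mathbf L}
\newcommand{\bP}{\mathbf P}\newcommand{\bR}{\mathbf R}
\newcommand{\bU}{\mathbf U}
\newcommand{\cA}{\mathcal A}\newcommand{\cB}{\mathcal B}
\newcommand{\cD}{\mathcal D}\newcommand{\cF}{\mathcal F}
\newcommand{\cO}{\mathcal O}\newcommand{\cU}{\mathcal U}
\newcommand{\ph}{\varphi}\newcommand{\eps}{\varepsilon}

\begin{document}

\title[Wave-front sets of distinguished representations]{Wave-front sets of distinguished representations of $p$-adic general linear groups}
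\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove the conjectures of Gourevitch and Sayag on wave-front sets of distinguished representations for general linear groups over $p$-adic fields.

Let $\bG$ be a product of general linear groups, $\bH\subset\bG$ any spherical subgroup, and $\pi$ any irreducible smooth representation with a non-zero $H$-invariant functional. We show that the wave-front orbit of $\pi$ meets $\fh^\perp$ in a non-empty Lagrangian subvariety. We also prove the twisted version, for every character of $H$. There is no restriction on $p$.

Both follow from a transfer theorem. We attach to $\pi$ a primitive ideal in the enveloping algebra of the complex Lie algebra $\fg$, whose variety is the closure of the wave-front orbit, and show that this ideal inherits distinction from $\pi$. Applications include a Littlewood--Richardson condition on socles of parabolic inductions, and necessary conditions for the existence of mixed models. For arbitrary reductive groups we obtain the analogous result for a class of induced representations.
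\end{abstract}

\maketitle

\section{Introduction}

The orbit method suggests that a representation of a reductive group $G$ can have an $H$-invariant functional only if its coadjoint orbit meets the annihilator $\fh^\perp$ of the Lie algebra of $H$. For real groups and spherical subgroups, Gourevitch and Sayag \cite{GS1} proved this for the nilpotent orbit attached to an irreducible representation, extending a theorem of Vogan \cite{Vog91}. In \cite[\S 10]{GS1} they conjectured the same statement, and a twisted version of it, for wave-front sets of representations of $p$-adic groups.

Their proof uses the annihilator of the representation in the enveloping algebra, which has no evident $p$-adic counterpart. In fact the conjectures cannot hold for all groups. Applied to the diagonal in $G\times G$, they imply that the maximal orbits in a wave-front set are geometrically conjugate, and Tsai \cite{Tsa} showed that this fails for a ramified unitary group. In this paper we prove the conjectures for general linear groups in characteristic zero.

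We need some notation. Let $F$ be a finite extension of $\mathbb Q_p$. Fix an embedding $F\subset\C$ and a non-trivial additive character $\psi$ of $F$. For an algebraic $F$-group $\bH$ we write $H=\bH(F)$ and $\fh=\mathrm{Lie}(\bH)\otimes_F\C$. A subgroup of a reductive group $\bG$ is \emph{spherical} if it has an open orbit on the flag variety over $\C$. A smooth character $\chi$ of $H$ has a \emph{differential}
$$d\chi=\ph_\chi+\sigma_\chi\in\fh^*,$$
where $\ph_\chi$ describes $\chi$ on unipotent elements and $\sigma_\chi$ describes $|\chi|$; see \S\ref{subsec:eig}. We have $\ph_\chi=0$ if $\chi$ is trivial on the unipotent radical. For $\ph\in\fh^*$ put $\ph+\fh^\perp=\{x\in\fg^*: x|_\fh=\ph\}$.

By a \emph{product of general linear groups} we mean a group $\prod_i\Res_{E_i/F}\GL_{n_i}$, with $E_i/F$ finite. A connected reductive group is \emph{of linear type} if the simply connected cover of its derived group is $\prod_i\Res_{E_i/F}\SL_{n_i}$. For such a group and $\pi\in\Irr(G)$, the maximal orbits in the wave-front set of $\pi$ lie in one complex nilpotent orbit $\cO(\pi)\subset\fg^*$ by \cite{MW}.

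\begin{introthm}[\S\ref{sec:main}]\label{thm:A}
Let $\bG$ be of linear type, $\bH\subset\bG$ a spherical subgroup and $\chi$ a smooth character of $H$. If $\pi\in\Irr(G)$ and $\Hom_H(\pi,\chi)\neq0$, then $\cO(\pi)\cap(\ph_\chi+\fh^\perp)$ is a non-empty Lagrangian subvariety of $\cO(\pi)$. In particular,
$$2\dim\big(\cO(\pi)\cap(\ph_\chi+\fh^\perp)\big)=\dim\cO(\pi).$$
\end{introthm}

The intersection may have no $F$-points, as happens for an elliptic torus in $\GL_2$. So the theorem is not a statement about the microlocal support of the functional. We prove it by supplying the missing annihilator ideal.

By \cite{Zel}, every $\pi\in\Irr(\GL_n(F))$ is the unique irreducible quotient of a representation
\begin{equation}\label{eq:std}
\zeta(\pi)=\nu^{e_1}S(\kappa_1,t_1)\times\dots\times\nu^{e_r}S(\kappa_r,t_r),\qquad e_1\le\dots\le e_r .
\end{equation}
Here $\nu=|\det|$, $e_j\in\R$, $\kappa_j$ is a unitary cuspidal representation of $\GL_{d_j}(F)$, and $S(\kappa,t)$ is the Speh representation, that is, the irreducible subrepresentation of $\nu^{(1-t)/2}\kappa\times\dots\times\nu^{(t-1)/2}\kappa$. The factors are unique up to order, and we fix an order as in \eqref{eq:std}.

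Let $\fq\subset\gl_n(\C)$ be the standard parabolic subalgebra having $d_1$ blocks of size $t_1$, then $d_2$ blocks of size $t_2$, and so on. Let $e$ be the character of $\fq$ equal to $e_j\tr$ on the blocks of the $j$-th group, and let $\rho_\fq$ be half the trace of the adjoint action of $\fq$. Define
$$I(\pi)=\Ann\big(\cU(\fg)\otimes_{\cU(\fq)}\C_{e-\rho_\fq}\big).$$
For a product of general linear groups we make this construction in each factor and for each $F$-embedding $E_i\to\C$. The ideal $I(\pi)$ is primitive and its variety is $\overline{\cO(\pi)}$. Its infinitesimal character records the real exponents of the cuspidal support of $\pi$.

\begin{introthm}[\S\ref{sec:main}]\label{thm:B}
Let $\bG$ be a product of general linear groups, $\bH\subset\bG$ a spherical subgroup and $\chi$ a smooth character of $H$. Let $\pi\in\Irr(G)$ and assume that $\Hom_H(\pi,\chi)\ne0$, or only that $\Hom_H(\zeta(\pi),\chi)\ne0$.

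Then there is a $\fg$-module with annihilator $I(\pi)$ that has an $(\fh,d\chi)$-equivariant functional vanishing on no non-zero submodule.
\end{introthm}

For $\pi\in\Irr(\GL_n(F))$ let $\lambda(\pi)$ be the partition of $\cO(\pi)$. Its transpose $\lambda^t(\pi)$ is the list of block sizes of $\fq$. Theorem \ref{thm:A} therefore gives explicit restrictions on Zelevinsky parameters.

\begin{introcor}[\S\ref{sec:appl}]\label{cor:LR}
Let $\pi_i\in\Irr(\GL_{n_i}(F))$, and let $\pi$ be an irreducible subrepresentation or quotient of $\pi_1\times\pi_2$. Then the Littlewood--Richardson coefficient $c^{\lambda(\pi)}_{\lambda(\pi_1),\lambda(\pi_2)}$ is non-zero.
\end{introcor}

In \S\ref{sec:appl} we also treat Rankin--Selberg, Shalika and Ginzburg--Rallis models, and non-homogeneous spherical varieties.

Finally, the method applies to certain induced representations of arbitrary reductive groups. Representations of Speh type are defined in \S\ref{subsec:GL}.

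\begin{introthm}[\S\ref{sec:beyond}]\label{thm:D}
Let $\bG$ be a connected reductive $F$-group, $\bP=\bL\bU$ a parabolic subgroup and $\tau\in\Irr(L)$. Assume that $\tau$ is one-dimensional, or that $\bL$ is of linear type and $\tau$ is of Speh type. Assume also that the real central exponent of $\tau$ lies in the closed negative chamber of $\bP$. Let $\cO\subset\fg^*$ be the orbit induced from $\cO(\tau)$, where $\cO(\tau)=\{0\}$ in the first case.

If $\bH\subset\bG$ is spherical and $\Hom_H(\Ind_P^G\tau,\chi)\neq0$, then $2\dim\big(\cO\cap(\ph_\chi+\fh^\perp)\big)=\dim\cO$.
\end{introthm}

\subsection{Related work}

The closest general result is \cite{GS2}, which extends the work of Prasad and Sakellaridis \cite{Pra} on generic representations. It places the wave-front set of a distinguished representation in the \emph{closure} of $G\cdot\fh^\perp(F)$. That closure often contains all nilpotent elements, for instance for $\GL_n\subset\GL_{n+1}\times\GL_n$, whereas many nilpotent orbits miss $\fh^\perp$.

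For particular subgroups of $\GL_n$ more is known. Offen and Sayag treated Klyachko models \cite{OS1,OS2,OS3}. For Rankin--Selberg models and representations of Arthur type, the expected condition follows from the work of Gurevich \cite{Gur} and Chan \cite{Ch1} on the non-tempered Gan--Gross--Prasad conjecture. Chan \cite{Ch2} later gave a criterion for the existence of these models for all irreducible representations. For $\Sp_{2n}\subset\GL_{2n}$ and Iwahori-spherical representations, Shtotland \cite{Sht} gives a condition in terms of the moment map of the dual Hamiltonian variety.

Theorem \ref{thm:B} is an instance of the Lefschetz principle. It differs from the functors studied in \cite{CW} in that the algebraic group stays the same, so that one can keep track of an arbitrary subgroup.

\subsection{Structure of the paper}

In \S\ref{sec:prel} we collect preliminaries on equivariant functionals, representations of $\GL_n$ and spherical subgroups.

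In \S\ref{sec:ideals} we consider three standard operations on functionals on $p$-adic representations: restriction to an orbit on a flag variety, Fourier expansion along a commutative unipotent subgroup, and passage to a Jacquet module. Each turns a functional into a simpler one. We show that for ideals of $\cU(\fg)$ each of them can be reversed, with the same modular characters.

In \S\ref{sec:Speh} we prove the transfer for Speh representations. Fourier expansions, as in \cite{BZ,JS}, reduce any spherical subgroup to a short list. For each member of the list, either there is no $p$-adic functional, or the ideal is distinguished by means of an open orbit.

In \S\ref{sec:main} we deduce Theorem \ref{thm:B}. The ordering in \eqref{eq:std} makes a generalized Verma module simple, and this keeps the annihilator from growing. Theorem \ref{thm:A} follows by the dimension count of \cite{Vog91,GS1}, with an extra central variable to account for $\ph_\chi$.

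In \S\ref{sec:appl} we give the applications. In \S\ref{sec:beyond} we prove Theorem \ref{thm:D} and discuss non-spherical subgroups.

\section{Preliminaries on functionals, wave-front sets and spherical subgroups}\label{sec:prel}

From now on algebraic subgroups are connected unless they are given as stabilizers or intersections. This loses nothing in the theorems above. For Lie algebras $\fs\subset\fh$, let $\tr_{\fh/\fs}$ be the character of $\fs$ given by the trace of its action on $\fh/\fs$. Parabolic induction is normalized.

\subsection{Eigenfunctionals and their weights}\label{subsec:eig}

Let $\chi$ be a smooth character of an open subgroup $H^+\subset H$ of finite index. Every unipotent element of $H$ lies in a divisible subgroup, hence in $H^+$. If it lies in a reductive subgroup, then it lies in an image of $\SL_2(F)$ and $\chi$ kills it. On the unipotent radical, $\chi$ is the composition of $\psi$ with an algebraic homomorphism to $\mathbb G_a$, which is $\bH$-invariant because $H^+$ is Zariski dense. Thus there is a unique $F$-homomorphism $f:\bH\to\mathbb G_a$ with $\chi=\psi\circ f$ on all unipotent elements. We put $\ph_\chi=df$. Differentials of homomorphisms to $\mathbb G_a$ will be called \emph{additive} characters of $\fh$. They vanish on the Lie algebras of reductive subgroups.

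Next, $|\chi|=\prod_j|\omega_j|^{s_j}$ with $F$-rational characters $\omega_j$ of $\bH$ and $s_j\in\R$. We put $\sigma_\chi=\sum s_jd\omega_j$. Both $\ph_\chi$ and $\sigma_\chi$ are additive in $\chi$ and commute with pull-back along algebraic homomorphisms. We call $\ph_\chi$ the \emph{additive part} of $d\chi=\ph_\chi+\sigma_\chi$.

\begin{defn}
An \emph{eigenfunctional of $\bH$ of weight $\alpha$} on a smooth representation is a non-zero functional that is $(H^+,\chi)$-equivariant, for some $H^+$ and $\chi$ as above with $d\chi=\alpha$.
\end{defn}

Under a surjective homomorphism of algebraic groups, the image of the group of $F$-points is open and of finite index. So if $\bH$ acts through a quotient, its eigenfunctionals are eigenfunctionals of that quotient.

\begin{lem}\label{lem:loc}
Let $\bH$ act on an $F$-variety $\mathbf Y$, and let $\cF$ be an $H$-equivariant $l$-sheaf on $Y$. If $\Gamma_c(Y,\cF)$ has an eigenfunctional of $\bH$ of weight $\alpha$, then some stalk $\cF_y$ has an eigenfunctional of the connected stabilizer $\bH_y^\circ$ of weight $\alpha-\tr_{\fh/\fh_y}$.
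\end{lem}
\begin{proof}
The functional gives an $H$-invariant functional on the compactly supported sections of $\cF\otimes\Ind_{H^+}^H\chi^{-1}$. By \cite[6.9, 6.15]{BZ} such a functional exists on a single $H$-orbit. Hence $\cF$ has a non-zero $(H^+,\chi)$-equivariant functional on one of the finitely many open $H^+$-orbits in it. By Frobenius reciprocity \cite[2.29]{BZ}, a stalk has a functional transforming by $\chi\,|\det\Ad_{\fh/\fh_y}|^{-1}$.
\end{proof}

Taking $\mathbf Y=\bG/\bP$ gives the following.

\begin{cor}\label{cor:geom}
Let $\bP=\bL\bU$ be a parabolic subgroup of a reductive group $\bG$. Suppose that $\Ind_P^G\tau$ has an eigenfunctional of $\bH$ of weight $\alpha$. Then the following holds after conjugating $(\bP,\tau)$ by an element of $G$. Let $\fs=\fh\cap\fp$ and let $\bH_L$ be the image of $(\bH\cap\bP)^\circ$ in $\bL$. The character $\alpha-\tr_{\fh/\fs}-\rho_\fp$ of $\fs$ descends to a character $\alpha_L$ of $\fh_L$, and $\tau$ has an eigenfunctional of $\bH_L$ of weight $\alpha_L$.
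\end{cor}

\subsection{Representations of general linear groups}\label{subsec:GL}

Let $E/F$ be a finite extension. We use two known results.

\begin{thm}[{\cite[\S 3]{Zel}}]\label{thm:Zel}
Let $\kappa$ be a cuspidal representation of $\GL_d(E)$. The normalized Jacquet module of $S(\kappa,t)$ along the stabilizer of a $k$-dimensional subspace vanishes unless $d$ divides $k$. If $k=dt'$ and $t=t'+t''$, it is $\nu^{-t''/2}S(\kappa,t')\boxtimes\nu^{t'/2}S(\kappa,t'')$.
\end{thm}

\begin{thm}[{\cite[I.16, I.17, II.2]{MW}, \cite{Var}}]\label{thm:MW}
For $\pi$ as in \eqref{eq:std}, the partition $\lambda^t(\pi)$ consists of the numbers $t_j$, each repeated $d_j$ times. The generalized Whittaker quotient of $\pi$ attached to an orbit $\cO$ vanishes unless $\cO\subset\overline{\cO(\pi)}$, and is one-dimensional for $\cO=\cO(\pi)$.
\end{thm}

In particular $\lambda(S(\kappa,t))$ has $t$ parts, all equal to $d$. A \emph{Speh representation} of a product of general linear groups will mean an exterior product of representations $\nu^{e_i}S(\kappa_i,t_i)$.

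Let $\bG$ be of linear type. Let $\bG_{sc}$ be the simply connected cover of its derived group, and $\bG^\sharp$ the corresponding product of general linear groups. Irreducible representations of $G$ and of $G^\sharp$ restrict to $G_{sc}$ as finite direct sums of $G^\sharp$-conjugate irreducible representations, and every irreducible representation of $G_{sc}$ occurs in one of $G^\sharp$ \cite{Sil,Tad}. So for $\pi\in\Irr(G)$ there is $\pi^\sharp\in\Irr(G^\sharp)$ such that each constituent of $\pi|_{G_{sc}}$ is a direct summand of $\pi^\sharp|_{G_{sc}}$. Generalized Whittaker quotients depend only on the restriction to $G_{sc}$, so $\cO(\pi)=\cO(\pi^\sharp)$. We say that $\pi$ is \emph{of Speh type} if $\pi^\sharp$ is a Speh representation.

\subsection{Pairs of finite type}

The reductions below do not obviously preserve sphericity, so we work with a weaker condition. In this subsection all groups are complex and $\bG$ is reductive.

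\begin{defn}
Let $\ph$ be an additive character of $\fh$. The pair $(\fh,\ph)$ is \emph{of finite type} if the Borel subalgebras $\fb\subset\fg$ with $\ph|_{\fh\cap\fb}=0$ form finitely many $\bH$-orbits.
\end{defn}

By \cite{Bri,Vin}, if $\bH$ is spherical then $(\fh,\ph)$ is of finite type for every $\ph$. Conversely, if $(\fh,0)$ is of finite type then $\bH$ is spherical. For spherical $\bH$ and $\ph=0$, the inequality in the next lemma is due to Li \cite{Li}.

\begin{lem}\label{lem:fin}
\begin{enumerate}[(i)]
\item The pair $(\fh,\ph)$ is of finite type if and only if $2\dim(\cO\cap(\ph+\fh^\perp))\le\dim\cO$ for every nilpotent orbit $\cO\subset\fg^*$.
\item Let $\fp=\fl\oplus\fu$ be parabolic with $\ph|_{\fh\cap\fu}=0$. Let $\fh_L$ be the image of $\fh\cap\fp$ in $\fl$, and $\ph_L$ the induced character. If $(\fh,\ph)$ is of finite type, so is $(\fh_L,\ph_L)$.
\item Let $\bA$ be a commutative unipotent subgroup normalized by $\bH$. Let $\eta\in\fa^*$ and $\fh'=\fh_\eta+\fa$. Let $\ph'$ be an additive character of $\fh'$ that equals $\ph$ on $\fh_\eta$ and $\eta$ on $\fa$. Then
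\begin{equation}\label{eq:incl}
\ph'+\fh'^\perp\subset\bA\cdot(\ph+\fh^\perp).
\end{equation}
If $(\fh,\ph)$ is of finite type, so is $(\fh',\ph')$.
\end{enumerate}
\end{lem}
\begin{proof}
(i) Let $\cB$ be the flag variety and $\Lambda=\{(\fb,x):x\in\fb^\perp\cap(\ph+\fh^\perp)\}$. The fiber of $\Lambda$ over $\fb$ is non-empty exactly when $\ph|_{\fh\cap\fb}=0$, and then its dimension is the codimension of the orbit of $\fb$. Stratifying by the dimension of orbits, we see that finite type is equivalent to $\dim\Lambda\le\dim\cB$. The fiber of $\Lambda$ over $x\in\cO\cap(\ph+\fh^\perp)$ is a Springer fiber, of dimension $\dim\cB-\frac12\dim\cO$ \cite[\S 3.3]{CG}. The claim follows.

(ii) Borel subalgebras of $\fl$ correspond to Borel subalgebras of $\fg$ contained in $\fp$, and the two vanishing conditions match. An element of $\bH$ carrying one of the latter to another lies in $\bP$.

(iii) Let $Z=\{x\in\fg^*:x|_\fa=\eta,\ x|_\fh=\ph\}$. For $Y\in\fa$ and $x$ with $x|_\fa=\eta$, the action of $\exp Y$ changes $x|_\fh$ by $X\mapsto\eta([X,Y])$. Choose a subspace $\fa_1\subset\fa$ on which this defines an isomorphism onto $(\fh/\fh_\eta)^*$. The action map $\fa_1\times Z\to\ph'+\fh'^\perp$ is then an isomorphism, which proves \eqref{eq:incl}. Since $\bH\cdot(\cO\cap Z)$ fibers over $\bH\eta$,
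\begin{align*}
\dim(\cO\cap(\ph'+\fh'^\perp))&=\dim(\cO\cap Z)+\dim\fh/\fh_\eta\\
&=\dim\bH\cdot(\cO\cap Z)\le\dim(\cO\cap(\ph+\fh^\perp)).
\end{align*}
Now apply (i).
\end{proof}

\section{Distinguished ideals}\label{sec:ideals}

In this section all groups are complex, $\bG$ is reductive, and ideals are two-sided. For a character $\alpha$ of $\fh$ put $\fh_\alpha=\{X-\alpha(X):X\in\fh\}\subset\cU(\fg)$.

\begin{defn}
An ideal $I\subset\cU(\fg)$ is \emph{$(\fh,\alpha)$-distinguished} if the right module $\cU(\fg)/(I+\fh_\alpha\cU(\fg))$ is non-zero. Equivalently, some $\fg$-module killed by $I$ has a non-zero $(\fh,\alpha)$-equivariant functional. It is \emph{faithfully} distinguished if moreover the annihilator of this right module is $I$.
\end{defn}

\subsection{Generalized Verma modules}

Let $\fp=\fl\oplus\fu$ be parabolic. For an $\fl$-module $N$ put
$$M_\fp(N)=\cU(\fg)\otimes_{\cU(\fp)}(N\otimes\C_{-\rho_\fp}),\qquad C_\fp(N)=\Hom_{\cU(\fp)}(\cU(\fg),N\otimes\C_{\rho_\fp}).$$
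Identify the opposite unipotent radical $\bar\bU$ with the open cell in $\bG/\bP$, and let $\cD$ be its ring of differential operators. Then $C_\fp(N)$ is the space of $N$-valued formal power series at $1\in\bar\bU$. As in \cite{Con}, $\cU(\fg)$ acts on it through a homomorphism independent of $N$,
$$\gamma:\cU(\fg)\to\cD\otimes\cU(\fl).$$
For $X\in\fg$, $\gamma(X)$ is the vector field of $X$ plus an element of $\C[\bar\bU]\otimes(\fl\oplus\C)$, and the second term vanishes for $X\in\bar\fu$.

Let $\Delta=\cD/\cD\fm_1$ be the module of delta functions, where $\fm_1$ is the maximal ideal of the point $1$. The vector fields of $\fp$ act on its generator by $\tr_{\fg/\fp}=-2\rho_\fp$. Hence the pull-back of $\Delta\otimes N$ under $\gamma$ is $M_\fp(N)$. Since $\Delta$ is a faithful $\cD$-module,
\begin{equation}\label{eq:ker}
\Ann M_\fp(N)=\ker\big(\cU(\fg)\to\cD\otimes(\cU(\fl)/\Ann N)\big).
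\end{equation}

Let $\fq$ be parabolic and let $e$ be a real linear combination of differentials of algebraic characters of the corresponding group. Put $I(\fq,e)=\Ann M_\fq(\C_e)$. This ideal depends only on the conjugacy class of $(\fq,e)$. Its variety is $\bG\cdot\fq^\perp$, the closure of the Richardson orbit of $\fq$ \cite{BB}. By Theorem \ref{thm:MW}, the variety of $I(\pi)$ is therefore $\overline{\cO(\pi)}$.

\begin{lem}\label{lem:Verma}
\begin{enumerate}[(i)]
\item If $\langle e,\beta\rangle\le0$ for all roots $\beta$ in the nilradical of $\fq$, then $M_\fq(\C_e)$ is simple.
\item If $e$ extends to a character of $\fg$, then the right module $\cU(\fg)/\fq_{e+\rho_\fq}\cU(\fg)$ is simple, with annihilator $I(\fq,e)$.
\item If in addition $\fg$ is a sum of general linear algebras, and in each of them the blocks of $\fq$ have equal size, then $I(\fq,e)$ is a maximal ideal.
\end{enumerate}
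\end{lem}
\begin{proof}
(i) This is the Casimir argument for the weakly fair range, cf.\ \cite[\S 8]{Vog84}. Let $\fm$ be the Levi factor of $\fq$ and $\rho_0$ the half sum of its positive roots. A proper non-zero submodule contains a highest weight vector of weight $e-\rho_\fq-\beta$, where $\beta$ is a non-empty sum of roots of the nilradical. Write $\beta=\beta_1+\beta_2$, with $\beta_2$ in the span of the roots of $\fm$ and $\beta_1$ orthogonal to it. Then $\beta_1\ne0$, $\langle e,\beta_1\rangle\le0$, and $-\beta_2$ is dominant for $\fm$. Thus
$$|e-\beta_1|^2+|\rho_0-\beta_2|^2>|e|^2+|\rho_0|^2,$$
although the Casimir element acts by a scalar. This is a contradiction.

(ii) The principal anti-automorphism turns this module into $M_\fq(\C_{-e})$, which is simple by (i). Its full dual is $C_\fq(\C_e)$, a faithful $\cD$-module. So its annihilator is $I(\fq,e)$ by \eqref{eq:ker}.

(iii) We may take $e=0$. Suppose that $\fq$ has $d$ blocks of size $t$ in a given factor. There the infinitesimal character is half the neutral element of the nilpotent orbit with $d$ Jordan blocks of size $t$. By \cite[Corollary A3]{BV}, the variety of the maximal ideal with this infinitesimal character is the closure of the orbit with the transposed partition. This is also the variety of the primitive ideal $I(\fq,0)$. An ideal strictly containing a prime ideal has a variety of smaller dimension \cite[\S 3]{BK}, so the two ideals coincide.
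\end{proof}

\subsection{Formal integration}

The next lemma is an elementary substitute for the direct image of $\cD$-modules.

Let $\mathbf S\subset\bH$ be a subgroup. Let $z_1,\dots,z_m$ be formal coordinates on $\bH/\mathbf S$ centered at the base point, and let $\Omega$ be the $\fh$-module of formal forms of top degree at that point. Evaluation at the base point identifies $\Omega\otimes\C_\alpha$ with the module coinduced from the character $\alpha-\tr_{\fh/\fs}$ of $\fs$. So an $(\fs,\alpha-\tr_{\fh/\fs})$-equivariant functional $\xi\ne0$ on an $\fh$-module $V$ lifts to a unique $\fh$-map
$$\Phi:V\to\Omega\otimes\C_\alpha .$$
Let $y=(y_1,\dots,y_m)$ be indeterminates, write $yz=\sum y_jz_j$, and extend $\Phi$ to $V[y]$ by $\C[y]$-linearity.

\begin{lem}\label{lem:int}
Let $*$ be an action of $\fh$ on $V[y]$ such that
\begin{equation}\label{eq:twist}
\Phi(X*v)=X\Phi(v)+X(yz)\,\Phi(v)\qquad(X\in\fh,\ v\in V[y]).
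\end{equation}
Then $(V[y],*)$ has a non-zero $(\fh,\alpha)$-equivariant functional.
\end{lem}
\begin{proof}
Define a functional $T$ on $\Omega[y]$ by $T(y^kf(z)\,dz)=((-\partial)^kf)(0)$ for multi-indices $k$. It kills the image of each operator $\partial_j+y_j$. For a vector field $\theta=\sum a_j\partial_j$ we have
$$(\mathrm{Lie}_\theta+\theta(yz))(f\,dz)=\sum_j(\partial_j+y_j)(a_jf)\,dz .$$
Hence $T\circ\Phi$ is $(\fh,\alpha)$-equivariant. Its restriction to $V$ is a non-zero multiple of $\xi$.
\end{proof}

\subsection{Parabolic induction}

We first reverse Corollary \ref{cor:geom}.

\begin{prop}\label{prop:ind}
Let $\fp=\fl\oplus\fu$ be parabolic, $N_0$ an $\fl$-module, $J=\Ann N_0$ and $I=\Ann M_\fp(N_0)$. Let $\fs=\fh\cap\fp$ and let $\fh_L$ be its image in $\fl$. Suppose that $\alpha-\tr_{\fh/\fs}-\rho_\fp$ descends to a character $\alpha_L$ of $\fh_L$, and that $J$ is $(\fh_L,\alpha_L)$-distinguished.
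\begin{enumerate}[(i)]
\item There is a $\fg$-module $V$ killed by $I$ with a non-zero $(\fh,\alpha)$-equivariant functional.
\item If $J$ is maximal and $M_\fp(N_0)$ is simple, then $V$ can be chosen so that every non-zero quotient of $V$ has annihilator $I$. In particular $I$ is faithfully $(\fh,\alpha)$-distinguished.
\end{enumerate}
\end{prop}
\begin{proof}
(i) Let $N$ be an $\fl$-module killed by $J$ with a non-zero $(\fh_L,\alpha_L)$-equivariant functional. Composing it with evaluation at the base point gives an $(\fs,\alpha-\tr_{\fh/\fs})$-equivariant functional on $C_\fp(N)$. Let $\Phi$ be its lift. For a formal function $f$ on $\bG/\bP$ we have
$$\Phi(fv)=f|_{\bH/(\bH\cap\bP)}\,\Phi(v),$$
since both sides are $\fh$-equivariant in $f\otimes v$ and agree at the base point.

Extend the $z_j$ to formal functions on $\bG/\bP$. Put $\cA=\cD\otimes(\cU(\fl)/J)$. Make $V=C_\fp(N)[y]$ an $\cA$-module by letting a vector field $\theta$ act as $\theta+\theta(yz)$, while functions and $\cU(\fl)$ act as before. Through $\gamma$ it becomes a $\fg$-module, killed by $I$ in view of \eqref{eq:ker}. It satisfies \eqref{eq:twist}, so Lemma \ref{lem:int} applies.

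(ii) Let $K\not\subset I$ be an ideal. We show that $\gamma(K)\cA=\cA$. This gives $KV=V$, which is the first assertion.

Grade $\cU(\fg)$ by the weights of the center of $\fl$, and grade each $M_\fp(N')$ by placing $N'$ in degree zero. Let $K_L\subset\cU(\fl)$ be the image of the degree zero part of $K$ under reduction modulo $\cU(\fg)\fu$, followed by the shift by $-\rho_\fp$. It is an ideal, and for every $N'$ the degree zero part of $KM_\fp(N')$ is $K_LN'$.

By simplicity $KM_\fp(N_0)=M_\fp(N_0)$, so $K_L\not\subset J$. By maximality $K_L+J=\cU(\fl)$. Hence $KM=M$ for $M=M_\fp(\cU(\fl)/J)=\cA/\cA\fm_1$.

The group $\bar\bU$ acts on $\cA$ by translations. The differential of this action is the commutator with $\gamma(\bar\fu)$, so it preserves $\gamma(K)\cA$. Thus $\cA/\gamma(K)\cA$, with right multiplication by functions, is a translation-equivariant $\C[\bar\bU]$-module. Such a module is the tensor product of $\C[\bar\bU]$ with its fiber at $1$. This fiber is $M/KM=0$, as required.

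Finally, let $\xi$ be the functional on $V$. The annihilator $K$ of $\cU(\fg)/(I+\fh_\alpha\cU(\fg))$ satisfies $\xi(KV)=0$, so $K=I$.
\end{proof}

\begin{cor}\label{cor:open}
Let $\fq$ be parabolic and $\fs=\fh\cap\fq$.
\begin{enumerate}[(i)]
\item If $\alpha=\tr_{\fh/\fs}+\rho_\fq$ on $\fs$, then $I(\fq,0)$ is $(\fh,\alpha)$-distinguished.
\item Suppose that $\fh$ is unimodular, $\fh+\fq=\fg$, and $\fs$ is the Lie algebra of a reductive subgroup. Then $I(\fq,0)$ is $(\fh,\ph)$-distinguished for every additive character $\ph$.
\end{enumerate}
\end{cor}
\begin{proof}
Part (i) is Proposition \ref{prop:ind}(i) with $N_0$ trivial. In (ii), $\ph$ and $\tr_{\fh/\fs}$ vanish on $\fs$. So does $-2\rho_\fq=\tr_{\fg/\fq}$, because $\fg/\fq=\fh/\fs$.
\end{proof}

\subsection{Fourier expansion}

\begin{prop}\label{prop:Fou}
Let $\bA$ be a commutative unipotent subgroup normalized by $\bH$. Let $\eta\in\fa^*$ and $\fh'=\fh_\eta+\fa$. Let $\alpha$ and $\alpha'$ be characters of $\fh$ and $\fh'$ such that
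\begin{equation}\label{eq:alpha}
\alpha'|_\fa=\eta,\qquad\alpha'|_{\fh_\eta}=\alpha-\tr_{\fh/\fh_\eta}.
\end{equation}
Then every $(\fh',\alpha')$-distinguished ideal $I$ is $(\fh,\alpha)$-distinguished.
\end{prop}
\begin{proof}
Let $V$ be a module killed by $I$ with a non-zero $(\fh',\alpha')$-equivariant functional. Lift the functional to $\Phi:V\to\Omega\otimes\C_\alpha$, using the orbit $\bH\eta\subset\fa^*$. Each $Y\in\fa$ defines a function $f_Y$ on this orbit, and $Xf_Y=f_{[X,Y]}$ for $X\in\fh$. We have $\Phi(Yv)=f_Y\Phi(v)$, since both sides are $\fh$-equivariant in $Y\otimes v$ and agree at $\eta$.

Choose $Y_1,\dots,Y_m\in\fa$ such that the functions $z_j=f_{Y_j}-\eta(Y_j)$ are coordinates at $\eta$, and put $Y=\sum y_jY_j$. Let $\fg$ act on $V[y]$ by
$$X*v=(\Ad(\exp(-Y))X)\,v .$$
This is polynomial in $y$ because $\bA$ is unipotent. The ideal $I$ is $\Ad$-invariant, so it kills $V[y]$. For $X\in\fh$ we have $X*v=Xv+[X,Y]v$, which gives \eqref{eq:twist}. Apply Lemma \ref{lem:int}.
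\end{proof}

\subsection{Jacquet modules}

Let $\fg=\bigoplus_a\gl(V_a)$, and let $\fq$ have $d_a$ blocks of size $t_a$ in the factor $a$. Write $t_a=t_a'+t_a''$ with $t_a',t_a''\geq0$. Let $\fp=\fl\oplus\fu$ be the stabilizer of subspaces of dimensions $d_at'_a$. Let $\fq_L\subset\fl$ have $d_a$ blocks of size $t'_a$ in $\gl_{d_at'_a}$ and $d_a$ blocks of size $t''_a$ in $\gl_{d_at''_a}$. Let $\eps$ be the character of $\fl$ equal to $-\frac12t_a''\tr$ and $\frac12t'_a\tr$ on these two factors, as in Theorem \ref{thm:Zel}.

\begin{prop}\label{prop:Jac}
Let $\fu\subset\fh\subset\fp$, and let $\alpha$ be a character of $\fh/\fu$. If $I(\fq_L,\eps+\rho_\fp)\subset\cU(\fl)$ is $(\fh/\fu,\alpha)$-distinguished, then $I(\fq,0)$ is $(\fh,\alpha)$-distinguished.
\end{prop}
\begin{proof}
Put $I=I(\fq,0)$, and let $J\subset\cU(\fl)$ be its projection along $\fu\,\cU(\fg)+\cU(\fg)\bar\fu$. This is an ideal. Since $I$ is graded by the weights of the center of $\fl$, we have $J\subset I+\fu\,\cU(\fg)$. It follows that for any subalgebra $\fu\subset\fk\subset\fp$ and character $\beta$ of $\fk/\fu$,
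\begin{equation}\label{eq:iff}
1\in I+\fk_\beta\,\cU(\fg)\iff 1\in J+(\fk/\fu)_\beta\,\cU(\fl).
\end{equation}
So it suffices to prove that $J\subset I(\fq_L,\eps+\rho_\fp)$.

Put $\fq'=\fq_L\oplus\fu$ and $\beta=\eps+\rho_\fp+\rho_{\fq_L}=\eps+\rho_{\fq'}$. We claim that $I$ is $(\fq',\beta)$-distinguished. Granting this, \eqref{eq:iff} shows that $J$ kills a non-zero quotient of $\cU(\fl)/(\fq_L)_\beta\,\cU(\fl)$, and Lemma \ref{lem:Verma}(ii) gives the inclusion.

The claim can be checked in each factor. Write $V=\bigoplus_{j=1}^d(V'_j\oplus V''_j)$ with $\dim V_j'=t'$ and $\dim V''_j=t''$, so that $\fq'$ corresponds to the order $V'_1,\dots,V'_d,V''_1,\dots,V''_d$. Conjugate $\fq$ so that it corresponds to the order $V'_1\oplus V''_1,\dots,V'_d\oplus V''_d$. Let $\fq''\subset\fq$ correspond to $V'_1,V''_1,V'_2,V''_2,\dots$. Then $\fs=\fq'\cap\fq$ equals $\fq'\cap\fq''$, and on $\fs$ we have
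$$\tr_{\fq'/\fs}=\rho_{\fq'}-\rho_{\fq''},\qquad\rho_{\fq''}=\rho_\fq-\eps .$$
Thus $\tr_{\fq'/\fs}+\rho_\fq=\beta$, and Corollary \ref{cor:open}(i) applies.
\end{proof}

\section{Speh representations}\label{sec:Speh}

In this section $\bG=\prod_i\Res_{E_i/F}\GL(V_i)$. Subspaces of $V_i$ are $E_i$-subspaces.

\begin{thm}\label{thm:Speh}
Let $\pi$ be a Speh representation of $G$, and let $\xi$ be an eigenfunctional of $\bH\subset\bG$ on $\pi$, of weight $\alpha$ with additive part $\ph$. If $(\fh,\ph)$ is of finite type, then $I(\pi)$ is $(\fh,\alpha)$-distinguished.
\end{thm}

\subsection{Expansions and chains}

Let $(\bH,\xi)$ be any subgroup with an eigenfunctional on $\pi$, and let $\alpha$ and $\ph$ be its weight and the additive part. Let $W$ be a proper non-zero $\bH$-stable subspace of $V=V_i$. The unipotent radical $\bA(W)\cong\Hom(V/W,W)$ of its stabilizer is commutative and is normalized by $\bH$. The trace pairing identifies the dual space with $\Hom(W,V/W)$.

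As a smooth representation of $A(W)$, $\pi$ is the space of compactly supported sections of an $l$-sheaf on this dual space, whose stalks are the twisted coinvariants. Lemma \ref{lem:loc} therefore gives $\eta\in\Hom(W,V/W)$ and an eigenfunctional $\xi'$ of
$$\bH'=\bH_\eta^\circ\,\bA(W)$$
on $\pi$, whose weight $\alpha'$ satisfies \eqref{eq:alpha}. We call $(\bH',\xi')$ an \emph{expansion of $(\bH,\xi)$ along $W$, with parameter $\eta$}.

\begin{defn}
A \emph{chain of width $m\geq1$ and length $k\geq1$} in $V$ for $(\bH,\xi)$ is a sequence of $\bH$-stable subspaces $0=V^0\subset V^1\subset\dots\subset V^k$ with $\dim V^j=jm$, satisfying the following for $0<j<k$. The group $\bA(V^j)$ lies in $\bH$, and the restriction of $\ph$ to it is a map $\eta_j:V^j\to V/V^j$ with kernel $V^{j-1}$ and image $V^{j+1}/V^j$.
\end{defn}

Every non-zero $\bH$-stable subspace is a chain of length one. Since $\ph$ is $\bH$-invariant, the maps $\eta_j$ identify all the quotients $V^j/V^{j-1}$ with $V^1$ as representations of $\bH$.

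\begin{lem}\label{lem:chain}
Let $V^\bullet$ be a chain with $V^k\neq V$, and let $(\bH',\xi')$ be an expansion along $V^k$ with parameter $\eta$. Then $\eta(V^{k-1})=0$. The chain $V^\bullet$, and all chains in the other factors, remain chains for $(\bH',\xi')$. If $\eta$ is injective on $V^k/V^{k-1}$, then $V^\bullet$ extends to a chain of length $k+1$.
\end{lem}
\begin{proof}
If $k>1$, the functionals $\eta$ and $\eta_{k-1}$ agree on $\bA(V^k)\cap\bA(V^{k-1})=\Hom(V/V^k,V^{k-1})$, and $\eta_{k-1}$ vanishes there. So $\eta(V^{k-1})=0$. The groups $\bA(V^j)$ with $j<k$ act trivially on $V/V^{k-1}$, so they fix $\eta$. So do all subgroups of the other factors. Hence the unipotent groups defining the chains lie in $\bH'$, and the additive part of the weight is unchanged on them. For the last assertion, let $V^{k+1}$ be the preimage of the image of $\eta$.
\end{proof}

\subsection{Three necessary conditions}

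\begin{lem}\label{lem:van}
Let $\pi=S(\kappa,t)$ be a representation of $\GL(V)$ over $E$, with $\dim V=dt$.
\begin{enumerate}[(i)]
\item If $\pi$ has a non-zero $\Sp(V)$-invariant functional, then $t$ is even.
\item Let $\pi'=S(\kappa',t')$ be a representation of $\GL(V')$ over $E'$. If $\pi\boxtimes\pi'$ has a non-zero functional invariant under the graph of an $F$-isomorphism $\Res_{E/F}\SL(V)\to\Res_{E'/F}\SL(V')$, then $t=t'$.
\item Let $V=W\oplus W$. If $\pi$ has a non-zero functional on which $\left(\begin{smallmatrix}g&0\\0&g\end{smallmatrix}\right)\left(\begin{smallmatrix}1&Y\\0&1\end{smallmatrix}\right)$ acts by $\psi(\tr_{E/F}\tr Y)$ for all $g\in\SL(W)$ and all $Y$, then $d$ is even.
\end{enumerate}
\end{lem}
\begin{proof}
(i) This is due to Offen and Sayag. For odd $t$, $\pi$ has a Klyachko model other than the symplectic one \cite{OS1}, and distinct Klyachko models are disjoint \cite{OS2}.

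(ii) Under the isomorphism, a constituent of $\pi|_{\SL(V)}$ is contragredient to a constituent of $\pi'|_{\SL(V')}$. By Theorem \ref{thm:Zel}, $t-1$ is the largest corank of an $F$-parabolic subgroup along which $\pi$ has a non-zero Jacquet module. The same holds for each constituent, since they are conjugate under $\GL(V)$. This number is preserved by isomorphisms and by contragredients.

(iii) We may take $E=F$. Fix $v\ne0$ in the first copy of $W$, and let $\bH$ be its stabilizer in the given group. Start with the chain $V^1=Fv$ and apply Lemma \ref{lem:chain} repeatedly. The width is one, so each parameter is zero or injective on $V^k/V^{k-1}$. We reach a pair $(\bH',\xi')$ and a chain of length $k$ such that either $V^k=V$, or $\bA(V^k)\subset\bH'$ acts trivially on $\xi'$. Thus $\xi'$ factors through the Jacquet module along the stabilizer of $V^k$, and is a Whittaker functional for $\GL(V^k)$. By Theorems \ref{thm:Zel} and \ref{thm:MW}, $k=d$.

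Identify $\fg^*$ with $\fg$ by the trace form, and take $x'\in\ph'+\fh'^\perp$. It induces $\eta_j:V^j\to V/V^j$ for $j<k$ and preserves $V^k$. So $\dim\C[x']v=k$. All the groups $\bA(V^j)$ fix $v$. By \eqref{eq:incl} there is therefore $x\in\ph+\fh^\perp$ with $\dim\C[x]v=k$. It has the form
$$x=\begin{pmatrix}B&C\\1&D\end{pmatrix},\qquad B+D=2c+v\otimes w,\quad c\in\C,\ w\in W_\C^*.$$
Conjugating by $\left(\begin{smallmatrix}1&D-c\\0&1\end{smallmatrix}\right)$, which fixes $v$, we may assume that $D=c$. Subtracting a scalar, or an operator with image in $\C v$, does not change $\C[x]v$. So we may assume that $B=D=0$. Then $\C[x]v=\C[C]v\oplus\C[C]v$ has even dimension.
\end{proof}

\subsection{Irreducible spherical subgroups}

Let $W_i$ be $E_i$-vector spaces of dimension at least $2$, and let $k_i\ge1$. Let $\bR\subset\prod_i\Res_{E_i/F}\GL(W_i)$ be a reductive subgroup that contains the center and is irreducible on each $W_i$. Assume that $\bR$, embedded diagonally, is spherical in $\prod_i\Res_{E_i/F}\GL(W_i)^{k_i}$.

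Let $\Sigma$ be the set of pairs $a=(i,\iota)$, where $\iota:E_i\to\C$ is an $F$-embedding. Put $W_a=W_i\otimes_\iota\C$, $m_a=\dim W_a$ and $k_a=k_i$. Thus $\fr\subset\bigoplus_{a\in\Sigma}\gl(W_a)$.

\begin{lem}\label{lem:list}
There is a partition of $\Sigma$, stable under $\mathrm{Aut}(\C/F)$, such that $\fr$ is the direct sum of its projections $\fr_T$ to the parts $T$, and each part is of one of the following kinds.
\begin{enumerate}[(a)]
\item $T=\{a\}$, $k_a=1$, and $\fr_T$ is $\gl_m$, $\C\oplus\fso_m$, $\C\oplus\fsp_m$ or $\gl_{m/2}\oplus\gl_{m/2}$, where $m=m_a$.
\item $\sum_{a\in T}k_a=2$, and $\fr_T$ is the sum of the center and a copy of $\fsl_m$ that maps isomorphically onto each $\fsl(W_a)$, $a\in T$.
\item $\sum_{a\in T}k_a=3$, and $\fr_T$ is as in (b) with $m=2$.
\end{enumerate}
\end{lem}
\begin{proof}
For any $T\subset\Sigma$ let $\bar\fr_T$ be the projection of $\fr$ to $\bigoplus_{a\in T}\gl(W_a)/\C$. Sphericity gives
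\begin{equation}\label{eq:dim}
\dim\bar\fr_T\ge\sum_{a\in T}k_a\binom{m_a}2 .
\end{equation}
Since $W_i$ is irreducible, $\mathrm{Aut}(\C/\iota E_i)$ permutes the isotypic components of $W_a$ transitively. So the simple summands of $W_a$ have equal dimension. By Kr\"amer's classification \cite{Kra}, the reductive spherical subalgebras of $\fsl_m$ with this property are
$$\fsl_m,\qquad\fso_m\ (m\ge3),\qquad\fsp_m\ (m\ge4),\qquad\fs(\gl_n\oplus\gl_n)\ (m=2n).$$
Thus $\bar\fr_a$ is one of these, and we say that $a$ has type I, II, III or IV accordingly. Note that $\fsl_n\oplus\fsl_n$ is not spherical in $\fsl_{2n}$. By \eqref{eq:dim}, $k_a=1$ unless $a$ has type I.

Suppose that a simple ideal $\fj\subset\fr$, of rank $r$, acts non-trivially on $W_a$ and $W_b$ with $a\ne b$. We claim that both have type I. Put
$$x_a=2\dim\bar\fr_a-m_a(m_a-1)-\dim\fj .$$
Since $\dim\bar\fr_{\{a,b\}}\le\dim\bar\fr_a+\dim\bar\fr_b-\dim\fj$, \eqref{eq:dim} gives $x_a+x_b\ge0$. In the four types $x_a$ equals, respectively,
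$$r,\qquad-\dim\fj,\qquad-m_a(m_a-3)/2,\qquad-r^2 .$$
So one index, say $b$, has type I, and $\fj\cong\fsl_{r+1}$. This excludes type III for $a$. The inequality excludes type II, and allows type IV only if $r=1$. In that case $m_a=4$ and $m_b=2$. A Galois element that fixes $a$ and exchanges the two summands of $W_a$ carries $\fj$ to the other simple ideal acting on $W_a$. It therefore carries $b$ to some $b'\ne b$. Then $\dim\bar\fr_{\{a,b,b'\}}=7<6+1+1$, contrary to \eqref{eq:dim}. The claim follows.

Put two indices of type I in the same part if the same simple ideal acts on them, and let the other indices be singletons. Then $[\fr,\fr]$ is the direct sum of its projections to the parts. Let $s$ be the number of indices of type IV. Modulo scalars, the center of $\fr$ embeds in $\C^s$. The orbits of $[\bR,\bR]$ on the flag variety have codimension at least $s$, so this embedding is onto. Hence $\fr=\bigoplus_T\fr_T$.

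Finally, for a part of type I, \eqref{eq:dim} reads $\sum_{a\in T}k_a\le2(m+1)/m$.
\end{proof}

\subsection{Proof of Theorem \ref{thm:Speh}}

We use induction on $\dim\bG$, starting from the trivial group. After a twist we may assume that $\pi=\boxtimes_i\pi_i$ with $\pi_i=S(\kappa_i,t_i)$ unitary and $\dim V_i=d_it_i$. Then $I(\pi)=I(\fq,0)$, where $\fq$ has $d_i$ blocks of size $t_i$ in each factor over $i$. We may also enlarge $\bH$ so that it contains the center of $\bG$.

\medskip\noindent\emph{Step 1: choice of the subgroup.}
By Lemma \ref{lem:fin}(iii) and Proposition \ref{prop:Fou}, we are free to replace $(\bH,\xi)$ by any pair obtained from it by finitely many expansions. Choose such a pair, and a chain $V_i^\bullet$ in every $V_i$, so that the sum of the widths $m_i$ is minimal. Subject to this, let the sum of the lengths $k_i$ be maximal. By minimality, $\bH$ is irreducible on each $W_i:=V_i^1$.

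Suppose that $V_i^{k_i}\neq V_i$ for some $i$, and expand along this subspace. By Lemma \ref{lem:chain} the chains persist, so the new group is still irreducible on $V_i^{k_i}/V_i^{k_i-1}$. The parameter is equivariant for the new group, hence zero or injective on this quotient. By maximality it is zero.

So we may assume that $\bU\subset\bH\subset\bP$ for a maximal parabolic subgroup $\bP=\bL\bU$, and that $\xi$ factors through the coinvariants $\pi_U$. By Theorem \ref{thm:Zel}, $\pi_U$ is a Speh representation of $L$, and $I(\pi_U)=I(\fq_L,\eps+\rho_\fp)$ in the notation of Proposition \ref{prop:Jac}. The pair $(\fh/\fu,\ph)$ is of finite type by Lemma \ref{lem:fin}(ii). The induction hypothesis and Proposition \ref{prop:Jac} finish this case.

\medskip\noindent\emph{Step 2: the structure of $\bH$.}
Now assume that $V_i^{k_i}=V_i$ for all $i$. Let $\bP=\bL\bU$ be the stabilizer of all the chains. The maps $\eta_j$ identify $\bL$ with $\prod_i\Res_{E_i/F}\GL(W_i)^{k_i}$. The groups $\bA(V_i^j)$ generate $\bU$, so
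$$\bH=\bR\ltimes\bU,$$
where $\bR=\bH\cap\bL$ lies in the diagonal $\prod_i\Res_{E_i/F}\GL(W_i)$. The group $\bR$ is irreducible on each $W_i$, hence reductive. It acts on $\fu$ by copies of the representations $\gl(W_a)$, so $\fh$ is unimodular. Lemma \ref{lem:fin}(ii), applied to the opposite parabolic $\bar\fp$, shows that $\bR$ is spherical in $\bL$.

By irreducibility, the maximal split central torus of $\bR$ acts on each $W_i$ by scalars. The central character of $\pi$ is unitary, and $F$-rational characters of $\bH$ are determined by their restrictions to this torus. Therefore $\alpha=\ph$.

The $i$-th factor of $(\bU,\ph)$ defines the generalized Whittaker quotient for the partition with $m_i$ parts equal to $k_i$. So $k_i\le d_i$ by Theorem \ref{thm:MW}.

\medskip\noindent\emph{Step 3: factors with $k_i=d_i$.}
For such $i$ this quotient of $\pi_i$ is one-dimensional. Hence $\xi=\xi_i\otimes\xi'$, where $\xi_i$ is an eigenfunctional of $\bH_i=\Res_{E_i/F}\GL(W_i)\ltimes\bU_i$. Its weight $\ph_i$ is additive, as the central character is unitary. We have $\fh_i+\bar\fp_i=\fg_i$ with reductive intersection, and $\bar\fp_i$ has $d_i$ blocks of size $t_i$. By Corollary \ref{cor:open}(ii), $I(\pi_i)$ is $(\fh_i,\ph_i)$-distinguished.

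The functional $\xi'$ is an eigenfunctional of the image $\bH'$ of $\bH$ in the product of the other factors, and $\alpha$ is the sum of the pull-backs of the two weights. The group $\bH'$ is spherical, because $\bR$ is spherical in $\bL$. We apply the induction hypothesis to $\xi'$ and take the tensor product of the two modules.

\medskip\noindent\emph{Step 4: the remaining subgroups.}
Assume that $k_i<d_i$ for all $i$. Then $m_i=d_it_i/k_i\ge2$, and Lemma \ref{lem:list} applies. The algebras $\fg$ and $\fh$ decompose according to the parts $T$. By Corollary \ref{cor:open}(ii), it suffices to find in each part a conjugate of $\fq$ whose $\bH$-orbit is open and has reductive stabilizer. We drop $T$ from the notation.

The partition is Galois stable, so the Galois conjugates of a simple ideal of $\fr$ span an ideal defined over $F$. For the ideals $\fsl$ and $\fsp$ used in the vanishing arguments below, the corresponding subgroup of $\bR$ is a restriction of scalars of a special linear or symplectic group. Its $F$-points are generated by unipotent elements, and thus fix $\xi$.

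\begin{itemize}
\item \emph{Case (a) with $\gl_m$.} Here $\pi_i$ has an $\SL(V_i)$-invariant functional, so it is a character and $d_i=1$. This contradicts $k_i<d_i$.

\item \emph{Case (a) with $\fso_m$ or $\fsp_m$.} In the symplectic case $t$ is even by Lemma \ref{lem:van}(i). So in both cases $V$ is an orthogonal sum of $d$ non-degenerate subspaces of dimension $t$. The resulting flag has an open orbit, and its stabilizer is reductive.

\item \emph{Case (a) with $\gl_{m/2}\oplus\gl_{m/2}$.} Here $\fh$ is the centralizer of an involution $s$ of trace zero. Write $V$ as a sum of $d$ subspaces of dimension $t$ such that $s$ maps the $j$-th onto the $(d+1-j)$-th. This is possible because $t$ is even when $d$ is odd. For the resulting flag, $s\fq s$ is opposite to $\fq$. Hence $\fh+\fq=\fg$, and $\fh\cap\fq$ is the centralizer of $s$ in the Levi subalgebra $\fq\cap s\fq s$.

\item \emph{Case (b) with $T=\{a,b\}$.} The values of $t$ at $a$ and $b$ agree. This is clear if they lie over the same $i$, and follows from Lemma \ref{lem:van}(ii) otherwise. So we can take $\fq_a$ and $\fq_b$ to be opposite under the isomorphism $\fsl(V_a)\cong\fsl(V_b)$. The orbit is open, and modulo the center its stabilizer is a Levi subgroup.

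\item \emph{Case (b) with $T=\{a\}$ and $k_a=2$.} Here $V=W\oplus W$, and $d$ is even by Lemma \ref{lem:van}(iii). Let $\fq\subset\bar\fp$ be given by two opposite flags in the two copies of $W$, each with $d/2$ steps of dimension $t$. Then $\fr+\fq=\bar\fp$, so $\fh+\fq=\fg$. The intersection $\fh\cap\fq$ is a Levi subalgebra of $\fr$.

\item \emph{Case (c).} For each $a\in T$, the corresponding $d$ divides $2k_a$ and exceeds $k_a$. So $t=1$ and $\fq$ is a Borel subalgebra. The algebra $\fh$ is spherical. Its dimension modulo the center is $\dim\fu+3$, which is the dimension of the flag variety. Hence the stabilizer of the open orbit is finite modulo the center.
\end{itemize}
This completes the proof. \qed

\section{Proof of Theorems \ref{thm:A} and \ref{thm:B}}\label{sec:main}

\begin{proof}[Proof of Theorem \ref{thm:B}]
Write $\zeta(\pi)=\Ind_P^G\tau$, where $\tau$ is a Speh representation of $L$. We have $I(\tau)=\Ann N_0$ for $N_0=M_{\fq\cap\fl}(\C_e)$, and $M_\fp(N_0)=M_\fq(\C_e)$.

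Apply Corollary \ref{cor:geom} with $\alpha=d\chi$. The group $\bH_L$ is spherical in $\bL$, by Lemma \ref{lem:fin}(ii) with $\ph=0$. By Theorem \ref{thm:Speh}, $I(\tau)$ is $(\fh_L,\alpha_L)$-distinguished.

By Lemma \ref{lem:Verma}(iii), $I(\tau)$ is maximal. By Lemma \ref{lem:Verma}(i) and the ordering in \eqref{eq:std}, $M_\fp(N_0)$ is simple. Proposition \ref{prop:ind}(ii) gives a module with a non-zero $(\fh,d\chi)$-equivariant functional, all of whose non-zero quotients have annihilator $I(\pi)$. It remains to divide by the largest submodule on which the functional vanishes.
\end{proof}

The proof also shows that $I(\pi)$ is faithfully $(\fh,d\chi)$-distinguished. The ordering of the exponents cannot be dropped. For instance, $\nu^{1/2}\times\nu^{-1/2}$ has a $\GL_2(F)$-invariant functional.

To pass from ideals to orbits we use the Gabber--Joseph inequality \cite[Theorem 9.11]{KL}. It says that the associated variety of a finitely generated $\fg$-module has at least half the dimension of the variety of its annihilator.

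\begin{prop}\label{prop:orb}
Let $\bG$ be reductive and $\bH\subset\bG$ spherical. Let $\ph$ and $\sigma$ be characters of $\fh$, with $\ph$ additive. Let $I\subset\cU(\fg)$ be an ideal whose variety is the closure of a nilpotent orbit $\cO$. If $I$ is faithfully $(\fh,c\ph+\sigma)$-distinguished for infinitely many $c\in\C$, then $2\dim(\cO\cap(\ph+\fh^\perp))=\dim\cO$.
\end{prop}
\begin{proof}
Put $n=\frac12\dim\cO$. Add a central element $z$ to $\fg$. Let $M$ be the quotient of $\cU(\fg\oplus\C z)$ by the right ideal generated by $I$ and by the elements $X-\ph(X)z-\sigma(X)$ for $X\in\fh$. The associated variety of $M$ lies in
$$Y=\{(x,c)\in\overline\cO\times\C:\ x|_\fh=c\ph\}.$$

By the hypothesis and the Gabber--Joseph inequality, $M/M(z-c)$ has dimension at least $n$ for infinitely many $c$. By the Chinese remainder theorem, $M$ maps onto the direct sum of any finite number of these modules. If $M$ had dimension $n$, its multiplicity would be infinite. Hence $\dim Y\ge n+1$.

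By Lemma \ref{lem:fin}(i), the part of $Y$ with $c=0$ has dimension at most $n$. Since $\overline\cO$ is a cone, the rest of $Y$ is isomorphic to $\C^\times\times(\overline\cO\cap(\ph+\fh^\perp))$. So $\dim(\overline\cO\cap(\ph+\fh^\perp))\ge n$. By Lemma \ref{lem:fin}(i) again, each orbit in the boundary of $\cO$ contributes dimension less than $n$, and $\cO$ contributes at most $n$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:A}]
First let $\bG$ be a product of general linear groups. For $c\in F^\times$, replacing $\psi$ by $\psi(c^{-1}\,\cdot\,)$ multiplies $\ph_\chi$ by $c$ and changes neither $\sigma_\chi$ nor $I(\pi)$. So $I(\pi)$ is faithfully $(\fh,c\ph_\chi+\sigma_\chi)$-distinguished for all $c\in F^\times$. By Proposition \ref{prop:orb}, the intersection is non-empty and has the stated dimension. This argument applies to any eigenfunctional.

The moment map identifies $\cO(\pi)$ symplectically with an open subset of the cotangent bundle of the variety of conjugates of $\fq$, because centralizers in general linear groups are connected. The preimage of $\ph_\chi+\fh^\perp$ is a finite union of pieces lying over the $\bH$-orbits. A non-empty piece consists of the covectors whose restriction to the orbit is the closed $1$-form defined by $\ph_\chi$. Such a piece is Lagrangian.

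Now let $\bG$ be of linear type. We may enlarge $\bH$ by the connected center of $\bG$. The functional remains an eigenfunctional, and the intersection does not change, since nilpotent elements of $\fg^*$ vanish on the center. Let $\bH_1$ be the identity component of the preimage of $\bH$ in $\bG_{sc}$. It is spherical in $\bG^\sharp$. The functional is non-zero on some constituent of $\pi|_{G_{sc}}$, so it yields an eigenfunctional of $\bH_1$ on $\pi^\sharp$ with the restricted weight. Since $\cO(\pi)=\cO(\pi^\sharp)$, the first case applies.
\end{proof}

\section{Applications}\label{sec:appl}

\subsection{Parabolic induction}

\begin{proof}[Proof of Corollary \ref{cor:LR}]
Contragredients have the same partitions, so we may assume that $\pi\subset\pi_1\times\pi_2$. Let $\bP=\bL\bU\subset\GL_n$ be the parabolic subgroup of type $(n_1,n_2)$. Let $\bH\subset\GL_n\times\bL$ be the graph of $\bP\to\bL$. It is spherical by the Bruhat decomposition. By Frobenius reciprocity, $\pi\boxtimes\widetilde\pi_1\boxtimes\widetilde\pi_2$ has an $(H,\chi)$-equivariant functional with $\ph_\chi=0$.

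Under the trace form, $\fh^\perp$ consists of the pairs $(x,-x_\fl)$ with $x\in\fp$, where $x_\fl$ is the image of $x$ in $\fl$. Theorem \ref{thm:A} thus gives a nilpotent operator of type $\lambda(\pi)$ with an invariant subspace of type $\lambda(\pi_1)$ and quotient of type $\lambda(\pi_2)$. By the theorem of Green and Klein (see \cite{Ful}), such an operator exists if and only if the Littlewood--Richardson coefficient is non-zero.
\end{proof}

\subsection{Mixed models}

The following models are defined by characters of spherical subgroups. Their definitions, and the restrictions on nilpotent elements of $\ph_\chi+\fh^\perp$, are given in \cite[\S 7]{GS1}. These restrictions are statements of linear algebra over $\C$, so Theorem \ref{thm:A} gives the following.

\begin{cor}
\begin{enumerate}[(i)]
\item If $\pi\in\Irr(\GL_{n+k}(F))$ and $\tau\in\Irr(\GL_n(F))$ have a Rankin--Selberg model, then $|\lambda^t_j(\pi)-\lambda^t_j(\tau)|\le1$ for all $j$. For $k=1$ the hypothesis is $\Hom_{\GL_n(F)}(\pi,\tau)\ne0$.
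\item If $\pi\in\Irr(\GL_{2n}(F))$ has a Shalika model, twisted by any character of $\GL_n(F)$, then all parts of $\lambda(\pi)$ are even.
\item If $\pi\in\Irr(\GL_6(F))$ has a Ginzburg--Rallis model, then $\lambda(\pi)$ is $(6)$, $(5,1)$ or $(3,3)$.
\end{enumerate}
\end{cor}

\subsection{Non-homogeneous spherical varieties}

\begin{cor}
Let $\bG$ be of linear type and let $\mathbf X$ be a smooth spherical $\bG$-variety over $F$. If $\pi\in\Irr(G)$ is a quotient of $C_c^\infty(X)$, then $\cO(\pi)$ lies in the image of the moment map $T^*\mathbf X(\C)\to\fg^*$.
\end{cor}
\begin{proof}
The space $C_c^\infty(X)\otimes\widetilde\pi$ has an invariant functional. By Lemma \ref{lem:loc}, $\widetilde\pi$ has an eigenfunctional of some $\bG_x^\circ$ whose weight has zero additive part. This subgroup is spherical, since a Borel subgroup has finitely many orbits on $\mathbf X(\C)$. By Theorem \ref{thm:A}, which we proved for eigenfunctionals, $\cO(\pi)=\cO(\widetilde\pi)$ meets $\fg_x^\perp$. The latter is the image of $T^*_x\mathbf X(\C)$.
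\end{proof}

\section{Beyond general linear groups and spherical subgroups}\label{sec:beyond}

\begin{proof}[Proof of Theorem \ref{thm:D}]
Let $e$ be the differential of the central character of $\tau$, extended by zero on $[\fl,\fl]$. If $\tau$ is one-dimensional let $\fq_L=\fl$. Otherwise let $\fq_L\subset\fl$ be the parabolic subalgebra corresponding to the one that defines $I(\tau^\sharp)$. Put $N_0=M_{\fq_L}(\C_e)$ and $\fq=\fq_L\oplus\fu$. By Lemma \ref{lem:Verma}, $\Ann N_0$ is maximal and $M_\fp(N_0)=M_\fq(\C_e)$ is simple. The Richardson orbit of $\fq$ is $\cO$.

By Corollary \ref{cor:geom}, $\tau$ has an eigenfunctional of a spherical subgroup $\bH_L$, of weight $\alpha_L$. We claim that $\Ann N_0$ is $(\fh_L,\alpha_L)$-distinguished. If $\tau$ is one-dimensional this is clear, since $\alpha_L=e|_{\fh_L}$. Otherwise enlarge $\bH_L$ by the connected center and pass to $\tau^\sharp$, as in the proof of Theorem \ref{thm:A}. Theorem \ref{thm:Speh} gives a module, which we restrict to $[\fl,\fl]$ and on which we let the center of $\fl$ act by $e$. This proves the claim.

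By Proposition \ref{prop:ind}(ii), $I(\fq,e)$ is faithfully $(\fh,d\chi)$-distinguished for every choice of $\psi$. Apply Proposition \ref{prop:orb}.
\end{proof}

For subquotients of principal series, and in particular for Iwahori-spherical representations, the transfer needs no assumption on the subgroup.

\begin{prop}
Let $\bG$ be a product of general linear groups and $\bH\subset\bG$ any algebraic subgroup. Let $\pi$ be an irreducible subquotient of a principal series, with $\Hom_H(\pi,\chi)\ne0$. Then the conclusion of Theorem \ref{thm:B} holds, and
$$2\dim\big(\overline{\cO(\pi)}\cap\fh^\perp\big)\ge\dim\cO(\pi).$$
\end{prop}
\begin{proof}
In the proof of Theorem \ref{thm:B}, $\tau$ is now one-dimensional, so Theorem \ref{thm:Speh} is not needed. The module $\cU(\fg)/(I(\pi)+\fh_{d\chi}\cU(\fg))$ has annihilator $I(\pi)$, and its associated variety lies in $\overline{\cO(\pi)}\cap\fh^\perp$. Apply the Gabber--Joseph inequality.
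\end{proof}

We do not know whether this proposition holds for all $\pi\in\Irr(G)$. Steps 1--3 in the proof of Theorem \ref{thm:Speh} work for any subgroup, and sphericity is needed only to obtain the list in Step 4. We also leave open the case of inner forms of $\GL_n$, and that of local fields of positive characteristic.

\begin{thebibliography}{Vog84}

\bibitem[BV]{BV} D. Barbasch, D. Vogan, \emph{Unipotent representations of complex semisimple groups}, Ann. of Math. 121 (1985).

\bibitem[BZ]{BZ} I. N. Bernstein, A. V. Zelevinsky, \emph{Representations of the group $GL(n,F)$, where $F$ is a non-Archimedean local field}, Russian Math. Surveys 31 (1976).

\bibitem[BB]{BB} W. Borho, J.-L. Brylinski, \emph{Differential operators on homogeneous spaces I}, Invent. Math. 69 (1982).

\bibitem[BK]{BK} W. Borho, H. Kraft, \emph{\"Uber die Gelfand--Kirillov-Dimension}, Math. Ann. 220 (1976).

\bibitem[Bri]{Bri} M. Brion, \emph{Quelques propri\'et\'es des espaces homog\`enes sph\'eriques}, Manuscripta Math. 55 (1986).

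\bibitem[Ch1]{Ch1} K. Y. Chan, \emph{Restriction for general linear groups: the local non-tempered Gan--Gross--Prasad conjecture (non-Archimedean case)}, J. Reine Angew. Math. 783 (2022).

\bibitem[Ch2]{Ch2} K. Y. Chan, \emph{Quotient branching law for $p$-adic $(\GL_{n+1},\GL_n)$ I: generalized Gan--Gross--Prasad relevant pairs}, arXiv:2212.05919.

\bibitem[CW]{CW} K. Y. Chan, K. D. Wong, \emph{On the Lefschetz principle for $\GL(n,\C)$ and $\GL(m,\mathbb Q_p)$}, arXiv:2305.15766.

\bibitem[CG]{CG} N. Chriss, V. Ginzburg, \emph{Representation theory and complex geometry}, Birkh\"auser, 1997.

\bibitem[Con]{Con} N. Conze, \emph{Alg\`ebres d'op\'erateurs diff\'erentiels et quotients des alg\`ebres enveloppantes}, Bull. Soc. Math. France 102 (1974).

\bibitem[Ful]{Ful} W. Fulton, \emph{Eigenvalues, invariant factors, highest weights, and Schubert calculus}, Bull. Amer. Math. Soc. 37 (2000).

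\bibitem[GS1]{GS1} D. Gourevitch, E. Sayag, \emph{Annihilator varieties of distinguished modules of reductive Lie algebras}, with an appendix by I. Karshon, Forum Math. Sigma 9 (2021).

\bibitem[GS2]{GS2} D. Gourevitch, E. Sayag, \emph{Generalized Whittaker quotients of Schwartz functions on $G$-spaces}, arXiv:2001.11750.

\bibitem[Gur]{Gur} M. Gurevich, \emph{On restriction of unitarizable representations of general linear groups and the non-generic local Gan--Gross--Prasad conjecture}, J. Eur. Math. Soc. 24 (2022).

\bibitem[JS]{JS} H. Jacquet, J. Shalika, \emph{Exterior square $L$-functions}, in: Automorphic forms, Shimura varieties, and $L$-functions II, Academic Press, 1990.

\bibitem[Kr\"a]{Kra} M. Kr\"amer, \emph{Sph\"arische Untergruppen in kompakten zusammenh\"angenden Liegruppen}, Compositio Math. 38 (1979).

\bibitem[KL]{KL} G. Krause, T. Lenagan, \emph{Growth of algebras and Gelfand--Kirillov dimension}, revised edition, Amer. Math. Soc., 2000.

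\bibitem[Li]{Li} W.-W. Li, \emph{On the regularity of $D$-modules generated by relative characters}, Transform. Groups 27 (2022).

\bibitem[MW]{MW} C. M\oe glin, J.-L. Waldspurger, \emph{Mod\`eles de Whittaker d\'eg\'en\'er\'es pour des groupes $p$-adiques}, Math. Z. 196 (1987).

\bibitem[OS1]{OS1} O. Offen, E. Sayag, \emph{Global mixed periods and local Klyachko models for the general linear group}, Int. Math. Res. Not. (2008).

\bibitem[OS2]{OS2} O. Offen, E. Sayag, \emph{Uniqueness and disjointness of Klyachko models}, J. Funct. Anal. 254 (2008).

\bibitem[OS3]{OS3} O. Offen, E. Sayag, \emph{The $SL(2)$-type and base change}, Represent. Theory 13 (2009).

\bibitem[Pra]{Pra} D. Prasad, \emph{Generic representations for symmetric spaces}, with an appendix by Y. Sakellaridis, Adv. Math. 348 (2019).

\bibitem[Sht]{Sht} G. Shtotland, \emph{Relative Kazhdan Lusztig isomorphism for $GL_{2n}/Sp_{2n}$}, arXiv:2601.22846.

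\bibitem[Sil]{Sil} A. Silberger, \emph{Isogeny restrictions of irreducible admissible representations are finite direct sums of irreducible admissible representations}, Proc. Amer. Math. Soc. 73 (1979).

\bibitem[Tad]{Tad} M. Tadi\'c, \emph{Notes on representations of non-Archimedean $SL(n)$}, Pacific J. Math. 152 (1992).

\bibitem[Tsa]{Tsa} C.-C. Tsai, \emph{Geometric wave-front set may not be a singleton}, arXiv:2207.13445.

\bibitem[Var]{Var} S. Varma, \emph{On a result of Moeglin and Waldspurger in residual characteristic 2}, Math. Z. 277 (2014).

\bibitem[Vin]{Vin} E. B. Vinberg, \emph{Complexity of actions of reductive groups}, Funct. Anal. Appl. 20 (1986).

\bibitem[Vog84]{Vog84} D. Vogan, \emph{Unitarizability of certain series of representations}, Ann. of Math. 120 (1984).

\bibitem[Vog91]{Vog91} D. Vogan, \emph{Associated varieties and unipotent representations}, in: Harmonic analysis on reductive groups, Progr. Math. 101, Birkh\"auser, 1991.

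\bibitem[Zel]{Zel} A. V. Zelevinsky, \emph{Induced representations of reductive $p$-adic groups II}, Ann. Sci. \'Ecole Norm. Sup. 13 (1980).

\end{thebibliography}

\end{document}
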